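# The Kosterlitz–Thouless phase of quantum magnets and lattice bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional quantum XY model, and every easy-plane XXZ model, has a Berezinskii–Kosterlitz–Thouless (BKT) phase at all sufficiently low temperatures when the spin is large. We also prove a BKT transition for the two-dimensional Bose–Hubbard model at high density, and find the asymptotic value of its transition temperature. In dimension d ≥ 3 the same argument gives Bose–Einstein condensation for the Bose–Hubbard model. The proofs turn quantum fluctuations into a sparse random dilution of the classical XY model. The dilution is then removed by Wells' inequality and stochastic domination, following Dario and Garban.

## 1. Introduction

### 1.1 The problem and previous results

Berezinskii [Be] and Kosterlitz and Thouless [KT] predicted that two-dimensional easy-plane magnets and Bose fluids have algebraically decaying correlations at low temperature.

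For the *classical* XY model this was proved by Fröhlich and Spencer [FS], and later by other methods in [EL, AHPS]. For the classical XXZ model it was proved by Dunlop [Du] for small Δ, and recently by Garban and de Montgolfier [GM] for all |Δ| < 1.

For *quantum* spins in two dimensions, power-law upper bounds are known [KoT, BFU], and the XY ground state is ordered [KLS]. To my knowledge, no power-law lower bound at positive temperature was known for the quantum XY or XXZ model at any spin, or for the Bose–Hubbard model at any parameters.

In d ≥ 3, reflection positivity gives order in the XY model and condensation of hard-core bosons at half filling [DLS, KLS, ALSSY]. It does not apply to the Bose–Hubbard model at finite repulsion. Recent preprints establish condensation of dilute hard spheres in ℝ³ at some positive temperature [O1], and magnetization of the isotropic ferromagnet in d ≥ 3 [O2]. These results concern other models and do not address two dimensions.

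### 1.2 Results

Let G = (Λ,E) be a finite graph with all degrees between 1 and z. For O ⊂ Λ, let $C_{O,J}(u,v)=\langle\cos(\phi_u-\phi_v)\rangle$ in the classical XY model with weight
$$\exp\Big(J\sum_{xy\in E,\ x,y\in O}\cos(\phi_x-\phi_y)\Big).$$
Throughout, u ≠ v. Thus $C_{O,J}(u,v)=0$ unless u,v ∈ O.

We study the Gibbs states at inverse temperature β of the spin-S XXZ Hamiltonian and the grand-canonical Bose–Hubbard Hamiltonian:
$$H_{\rm XXZ}=-\sum_{xy\in E}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\big),$$
$$H_{\rm BH}=-\sum_{xy\in E}(a_x^*a_y+a_y^*a_x)+U\sum_x(n_x-\rho)^2 .$$
The real parameter ρ > 0 fixes the chemical potential.

**Theorem 1.** Let |Δ| < 1. There is δ = δ(z,Δ) > 0 with the following property. For every J > 0 there are $S_0$ and $K_0$, depending only on z, Δ and J, such that
$$\langle S^1_uS^1_v+S^2_uS^2_v\rangle\ \ge\ 4\delta^2S^2\,C_{\Lambda,J}(u,v)\qquad\text{for all } S\ge S_0,\ \beta\ge K_0/S^2 .$$

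For the Bose–Hubbard model we fix $0<K_0\le K_1$ and work in the regime
$$B/\rho\le U\le \rho/B,\qquad K_0\le\beta\rho\le K_1. \tag{1}$$

**Theorem 2.** Let $0<J<2K_0$. There is $B=B(z,J,K_0,K_1)$ such that (1) implies
$$\langle a_u^*a_v\rangle\ge\rho\,C_{\Lambda,J}(u,v)\qquad\text{and}\qquad \rho/3\le\langle n_u\rangle\le3\rho .$$

On ℤ^d, the function $C_{\Lambda,J}$ increases to a limit $C_J$ as Λ grows. We use two classical facts, with |·| the sup norm.

* For d = 2 there is $J_c\in(0,\infty)$ such that $C_J$ decays exponentially when $J<J_c$, and $C_J(u,v)\ge c/|u-v|$ when $J\ge J_c$ [FS, EL].
* For d ≥ 3 there is $J_c<\infty$ such that $\inf C_J>0$ when $J>J_c$ [FSS]; see also [DG, §1.2].

**Theorem 3.** Let d = 2 and $2K_1<J_c$. There are B, c > 0 such that (1) implies $\langle a_u^*a_v\rangle\le2\rho\, e^{-c|u-v|}$ in every box Λ ⊂ ℤ².

**Corollary.** The following hold for every infinite-volume limit of the two-point function along boxes in ℤ^d.

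1. Let |Δ| < 1, and let $S\ge S_0(d,\Delta)$ and $\beta\ge K_0(d,\Delta)/S^2$. Then $\langle S^1_uS^1_v+S^2_uS^2_v\rangle$ is at least $cS^2/|u-v|$ if d = 2, and at least $cS^2$ if d ≥ 3.
2. Fix any U > 0 and K > 0, put β = K/ρ, and let ρ be large enough.
   * If d = 2, then $\langle a_u^*a_v\rangle$ decays exponentially when $2K<J_c$, and is at least $c\rho/|u-v|$ when $2K>J_c$.
   * If d ≥ 3 and $2K>J_c$, then $\langle a_u^*a_v\rangle\ge c\rho$. This is Bose–Einstein condensation in the sense of off-diagonal long-range order.

In the sense of item 2, the planar Bose–Hubbard model has its BKT transition at temperature $(2/J_c+o(1))\rho$.

**Limitations.** Theorem 1 covers all low temperatures, but not small spins such as S = 1/2. Theorem 2 covers temperatures of the order of the transition temperature, but not β → ∞ at fixed ρ.

### 1.3 Method

We split the quantum world-line weight into nonnegative pieces, each with an associated set O ⊂ Λ. In each piece, the particle hops inside O have exactly the weights of the currents of a classical XY model. All other hops act as external charges. By Ginibre's inequality, such charges can only help the symmetrized two-point function.

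The quantum correlation is therefore bounded below by a *quenched* average of diluted classical correlations. We show that the dilution is dominated by a sparse Bernoulli percolation. The key idea of Dario and Garban [DG] then removes it.

## 2. Removing a sparse dilution

Put $\chi=\mathbf 1_u-\mathbf 1_v$. We use Ginibre's inequalities [Gi] in the following form.

**(G)** Consider a weight $\exp\sum_{m\in\mathbb Z^\Lambda}J_m\cos(m\cdot\phi)$ with summable $J_m\ge0$. The functions cos(m·φ) have nonnegative means and covariances. Hence their means increase with each coupling. Changing the signs of some couplings can only decrease these means.

Call a random set of sites, or of edges, **ε-sparse** if it is stochastically dominated by Bernoulli percolation of density ε. We use two criteria from [LSS].

**(D1)** If each site belongs to the set with conditional probability at most ε given the states of all other sites, then the set is ε-sparse.

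**(D2)** Given z, r and ε, every r-dependent set with small enough one-point probabilities is ε-sparse. In particular, if a set of sites is ε′-sparse with ε′ small enough, then its r-neighbourhood is ε-sparse, and so is the set of edges touching it.

The next lemma is the argument of [DG], iterated. That J′ may be arbitrarily close to J was first shown by Pei [Pe], using convexity.

**Lemma 4.** For 0 < J < J′ there is ε = ε(z,J,J′) > 0 such that, whenever Λ∖O is ε-sparse,
$$\mathbb E\,C_{O,J'}(u,v)\ge C_{\Lambda,J}(u,v).$$

*Proof.* Fix an edge xy and nonnegative couplings on all other edges. Let Z(t) and g(t) be the partition function and two-point function when xy has coupling t. For 0 ≤ h ≤ a we have Wells' inequality [We]:
$$\frac{Z(a-h)g(a-h)+Z(a+h)g(a+h)}{Z(a-h)+Z(a+h)}=\frac{\langle\cos(\chi\cdot\phi)\cosh(h\cos(\phi_x-\phi_y))\rangle_a}{\langle\cosh(h\cos(\phi_x-\phi_y))\rangle_a}\ge g(a).$$
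It follows from (G), because the cosh factor has nonnegative Fourier coefficients.

If 2h ≤ J′, then $Z(a+h)\le e^{J'}Z(a-h)$. Since g is increasing, we obtain
$$\alpha g(a-h)+(1-\alpha)g(a+h)\ge g(a),\qquad \alpha=(1+e^{J'})^{-1}.$$
With $t_j=(1-2^{-j})J'$, this gives $g(J')-g(t_{j+1})\ge\alpha\,(g(J')-g(t_j))$. Choose j with $t_j\ge J$. Then
$$\alpha^jg(0)+(1-\alpha^j)g(J')\ge g(J).$$

Apply this to one edge at a time. The model with coupling J′, with edges deleted independently with probability $\alpha^j$, has averaged correlation at least $C_{\Lambda,J}$. The lemma follows from (D2) and (G). ∎

## 3. Classical currents inside world lines

An *arc* is an oriented edge. A *hop configuration* t assigns a finite set $t_a\subset(0,1)$ of times to each arc a. We use the following notation.

* $k_a=|t_a|$, and $k_x=\sum_{a\ni x}k_a$, where the sum runs over arcs into and out of x.
* $\xi_x(s)$ is the number of hops into x minus the number out of x, up to time s.
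* $\partial t(x)=-\xi_x(1)$ is the divergence.
* dt is the product over arcs of $\sum_k \mathrm{Leb}^k/k!$.

Fix an integer D ≥ 1. Call $t_a$ **regular** if
$$\big|\,|t_a\cap(0,s]|-sk_a\big|\le D\qquad\text{for all } s.$$
If all arcs at x are regular, then
$$|\xi_x(s)-s\,\xi_x(1)|\le2zD. \tag{2}$$
So regular arcs can carry arbitrarily large currents through a site while barely changing its occupation.

Let $P_k$ be the probability that k independent uniform points form a regular set. Define
$$R(t_a)=\mathbf 1\{t_a\text{ regular}\}/\sqrt{P_{k_a}},\qquad \theta=(e\sqrt D)^{-1/D}.$$
Then θ → 1 as D → ∞, and
$$\int R^2\,d\mathrm{Leb}^k=1,\qquad R(t_a)=1\ \text{ if }k_a\le D,\qquad\theta^{k_a}R(t_a)\le1. \tag{3}$$

Only the last claim needs proof. For k > D, write $k=k_1+\dots+k_b$ with $1\le k_i\le D$ and b ≤ 2k/D. Cut (0,1) into consecutive intervals of lengths $k_i/k$. A set with exactly $k_i$ points in the i-th interval is regular. By Stirling's bounds,
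$$P_k\ge\frac{k!}{k^k}\prod_i\frac{k_i^{k_i}}{k_i!}\ge(e\sqrt D)^{-b}\ge\theta^{2k}.$$

We say that an arc is *inside* O if both its ends lie in O.

**Lemma 5.** For arcs inside O, let $\lambda_{(x,y)}=\lambda_{(y,x)}\ge\lambda>0$. Let F ≥ 0 be any function of the hops on the remaining arcs. For $q\in\mathbb Z^\Lambda$ put
$$I(q)=\int\mathbf 1\{\partial t=q\}\,F\prod_{a\text{ inside }O}\lambda_a^{k_a}R(t_a)^2\,dt .$$
Then
$$I(q+\chi)+I(q-\chi)\ge2\,C_{O,2\lambda}(u,v)\,I(q).$$

*Proof.* Fix the hops on the remaining arcs. Let q′ be their divergence, and put m = q − q′. By (3), the integral over the arcs inside O equals
$$\hat Z(m)=\sum_{k:\ \partial k=m}\ \prod_a\frac{\lambda_a^{k_a}}{k_a!}=\hat Z(0)\,\langle\cos(m\cdot\phi)\rangle .$$
The expectation is in the XY model with couplings $2\lambda_a$ inside O. The second equality follows by expanding its exponential weight. By (G),
$$\hat Z(m+\chi)+\hat Z(m-\chi)=2\hat Z(0)\langle\cos(m\cdot\phi)\cos(\chi\cdot\phi)\rangle\ge2\hat Z(m)\,C_{O,2\lambda}(u,v).$$
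Now integrate against F. ∎

## 4. The Bose–Hubbard model

Put K = βρ and γ = βU. Under (1),
$$\gamma\le K_1/B,\qquad\gamma\rho^2\ge K_0B,\qquad\rho\ge B.$$
All estimates in this section are uniform in the graph and in the parameters satisfying (1). Let **E** denote expectation when the $t_a$ are independent Poisson processes of rate K, and let ‖·‖ be the corresponding L² norm.

### 4.1 Site weights

Suppose |∂t(x)| ≤ 1. For n ∈ ℤ, regard $n+\xi_x$ as a function on the circle ℝ/ℤ. It makes $k_x$ unit steps, and one more at time 0 if ∂t(x) ≠ 0. At each step let j be the larger of the two values. Define
$$w_x=\sqrt{\gamma/\pi}\sum_{n:\ n+\xi_x\ge0}\exp\Big(-\gamma\int_0^1(n+\xi_x(s)-\rho)^2ds\Big)\prod_{\rm steps}\sqrt{j/\rho}.$$
If |∂t(x)| ≥ 2, put $w_x=1$.

The Dyson expansion of $e^{-\beta H}$ in the hopping term gives
$$\langle a_u^*a_v\rangle=\rho\,\frac{\mathcal Z(\chi)}{\mathcal Z(0)},\qquad\mathcal Z(q)=\mathbf E\Big[\mathbf 1\{\partial t=q\}\prod_xw_x\Big]. \tag{4}$$
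The extra steps at u and v supply the matrix element of $a_u^*a_v$.

*Reversal* is the map that reverses time and the direction of every hop. It preserves **E** and each $w_x$, and changes the sign of ∂t. Hence $\mathcal Z(\chi)=\mathcal Z(-\chi)$. The weight
$$w_x^0=\theta^{1+2k_x}\prod_{a\ni x}R(t_a)\in[0,1]$$
is also reversal invariant.

**Lemma 6.**

(a) $\|w^0_x-1\|\to0$ as D → ∞.

(b) For fixed D and large B, we have $w_x\ge w_x^0$ for all t.

(c) $\|w_x-1\|\to0$ as B → ∞.

*Proof.* Part (a) follows from (3) and bounded convergence.

For (b) we may assume that |∂t(x)| ≤ 1 and that all arcs at x are regular. By (2), $|\xi_x|\le2zD+1$. Choose b with $\pi^{-1/2}\int_{-b}^be^{-s^2}ds>\theta^{1/2}$, and keep only the terms with $|n-\rho|\le b/\sqrt\gamma$.

As B → ∞ we have γ → 0 and $\rho\sqrt\gamma\to\infty$. So for large B every step factor is at least $\theta^{1/2}$. The normalized sum of the exponentials converges to the Gaussian integral above, so it too is at least $\theta^{1/2}$. Thus $w_x\ge\theta^{1+k_x}$, which is at least $w^0_x$ by (3).

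For (c), write $k=k_x$ and $\zeta=\sqrt\gamma\,|n+\int_0^1\xi_x-\rho|$. By Jensen's inequality the exponential is at most $e^{-\zeta^2}$. Once γ ≤ 1 ≤ γρ², each step has $j/\rho\le1+\zeta+k/\rho$. When |∂t(x)| ≤ 1 we therefore get, with an absolute constant $C_0\ge1$,
$$w_x\le\sqrt{\gamma/\pi}\sum_ne^{-\zeta^2}(1+\zeta+k/\rho)^{\frac{k+1}2}\le C_0^{k+1}\Big[(k+1)^{\frac{k+1}4}+(k/\rho)^{\frac{k+1}2}\Big].$$
The final bound also holds when $w_x=1$. It decreases in ρ, and for large ρ its square is summable against $(2zK_1)^k/k!$.

For fixed k we have $|\xi_x|\le k$, so $w_x\to1$ uniformly, by convergence of Gaussian Riemann sums. Dominated convergence proves (c). ∎

### 4.2 Stability

**Lemma 7.** There is $\kappa=\kappa(z,K_1)>0$ with the following property. For each x let $f_x$ be a real, reversal-invariant function of the hops at x, with $\|f_x\|\le\kappa$. For X ⊂ Λ put
$$\Psi_X(\phi)=\mathbf E\Big[e^{i\phi\cdot\partial t}\prod_{x\in X}(1+f_x)\Big].$$
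Then $\Psi_X(\phi)>0$, and $\tfrac12\le\Psi_X(\phi)/\Psi_{X\setminus x}(\phi)\le\tfrac32$ for x ∈ X.

*Proof.* We use Dobrushin's induction for polymer models [Do]. Fix φ. By reversal, $\Psi_X$ is real. Also
$$\Psi_\emptyset=\prod_{xy\in E}e^{2K(\cos(\phi_x-\phi_y)-1)}>0.$$
The normalized complex measure $\mathbf E_\phi=\mathbf E[\,\cdot\,e^{i\phi\cdot\partial t}]/\Psi_\emptyset$ is a product over edges. Each factor has mass 1 and density of modulus at most $e^{4K}$.

Each edge influences at most two of the $f_x$. Finner's generalized Hölder inequality [Fi] therefore gives $\mathbf E\prod_{y\in Y}|f_y|\le\prod_{y\in Y}\|f_y\|$. Hence
$$\Big|\mathbf E_\phi\prod_{y\in Y}f_y\Big|\le(\kappa e^{4zK_1})^{|Y|}.$$

Expand the product over X, and sort the terms containing $f_x$ by the connected component Y of x. With $\bar Y$ denoting Y together with its neighbours,
$$\Psi_X=\Psi_{X\setminus x}+\sum_{\substack{x\in Y\subset X\\Y\text{ connected}}}\mathbf E_\phi\Big[\prod_{y\in Y}f_y\Big]\,\Psi_{X\setminus\bar Y}.$$
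By induction on |X|, we have $0<\Psi_{X\setminus\bar Y}\le2^{(z+1)|Y|}\Psi_{X\setminus x}$. At most $(ez)^m$ connected sets of size m contain x. So for small κ,
$$\Big|\frac{\Psi_X}{\Psi_{X\setminus x}}-1\Big|\le\sum_{m\ge1}\big(ez\,2^{z+1}e^{4zK_1}\kappa\big)^m\le\frac12 .\qquad∎$$

### 4.3 The random dilution

Let ε ∈ (0,1/3). By Lemma 6, if D is large and then B is large, we have $w_x\ge w^0_x$, and both $\|w_x-1\|$ and $\|w^0_x-1\|$ are at most εκ/2. Define $w_x^1$ by
$$w_x=(1-\varepsilon)w_x^0+\varepsilon w_x^1 .$$
Then $w^1_x\ge0$ and $\|w_x^1-1\|\le\kappa$. Expanding the product in (4) gives $\mathcal Z(q)=\sum_{O\subset\Lambda}I_O(q)$, where
$$I_O(q)=(1-\varepsilon)^{|O|}\varepsilon^{|\Lambda\setminus O|}\,\mathbf E\Big[\mathbf 1\{\partial t=q\}\prod_{x\in O}w_x^0\prod_{x\notin O}w_x^1\Big].$$

Sample O with probability $I_O(0)/\mathcal Z(0)$. Integrating Lemma 7 over φ shows that exchanging one factor $w^0_x$ for $w_x^1$ changes the expectation in $I_O(0)$ by a factor of at most 3. Thus x ∉ O has conditional probability at most 3ε given all other sites. By (D1),
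$$\Lambda\setminus O\ \text{ is }3\varepsilon\text{-sparse}. \tag{5}$$

### 4.4 Proof of Theorem 2

Choose $J'\in(J,2K_0)$, and let 3ε be small enough for Lemma 4. In §4.3 take D large enough that also $2K_0\theta^4\ge J'$.

An arc inside O enters $I_O$ only through the divergence constraint and the factor $(K\theta^4)^{k_a}R(t_a)^2$. So Lemma 5 applies. Together with (4), (5) and Lemma 4, it gives
$$\langle a_u^*a_v\rangle=\rho\sum_O\frac{I_O(\chi)+I_O(-\chi)}{2\mathcal Z(0)}\ge\rho\,\mathbb E\,C_{O,J'}(u,v)\ge\rho\,C_{\Lambda,J}(u,v).$$

For the density, define $\tilde w_u$ by inserting n/ρ in the sum defining $w_u$ when ∂t(u) = 0, and put $\tilde w_u=1$ otherwise. This function is reversal invariant. The proof of Lemma 6(c), with k + 3 in place of k + 1 in the exponents, gives $\|\tilde w_u-1\|\to0$. Replacing $w_u$ by $\tilde w_u$ multiplies $\mathcal Z(0)$ by $\langle n_u\rangle/\rho$. By Lemma 7 this ratio lies in [1/3,3]. ∎

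### 4.5 Proof of Theorem 3

We need two more classical inequalities for XY models with nonnegative couplings.

* *Lieb–Rivasseau* [LR]. Let x ∈ Q and v ∉ Q, and let ∂Q be the inner boundary of Q. Then $C(x,v)\le\sum_{y\in\partial Q}C_Q(x,y)C(y,v)$, where $C_Q$ uses only the couplings inside Q.
* *Transverse monotonicity* [KPV, BLU]. In a field $\sum h_y\cos\phi_y$ with $h_y\ge0$, the correlation $\langle\sin\phi_y\sin\phi_v\rangle_h$ is at most its value at h = 0.

Put $J=2K_1$. For a set ω of edges, let $C^\omega$ be the XY correlation with coupling ∞ on ω and J elsewhere. It is increasing in ω.

**Reduction to a classical model.** Use §4.3 with a small ε. The numbers $I_O(q)$ are the Fourier coefficients of a function of φ, which is positive by Lemma 7. Since $w^0_x$ factorizes over arcs, this function is proportional to
$$\prod_{xy\text{ inside }O}e^{2K\theta^4\cos(\phi_x-\phi_y)}\ \prod_Xg_X(\phi).$$
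Here X runs over the components of Λ∖O, and $g_X$ is the expectation over the edges touching X.

Each $g_X$ is real, even and rotation invariant, depends only on the angles in $\bar X$, and has summable nonnegative Fourier coefficients. It never vanishes, so it is positive. By the Wiener–Lévy theorem, $\log g_X=\sum c_m\cos(m\cdot\phi)$ with $\sum|c_m|<\infty$, where each m is supported in $\bar X$ and sums to zero.

Replace every $c_m$ by $|c_m|$, raise $2K\theta^4$ to J, and add infinite couplings on all edges touching Λ∖O. By (G), each operation increases the two-point function. The last one makes the terms cos(m·φ) constant. Hence $I_O(\chi)\le I_O(0)\,C^\omega(u,v)$, where ω is the set of edges touching Λ∖O. By (4), (5) and (D2),
$$\langle a_u^*a_v\rangle\le\rho\,\bar C(u),\qquad\bar C(x):=\mathbb E\,C^\omega(x,v),$$
where ω is now Bernoulli edge percolation with a density ε′ as small as we wish.

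**Decay of $\bar C$.** Choose ℓ with $\sum_{|y|=\ell}C_J(0,y)\le1/4$. Suppose |x − v| > ℓ. Let Q be the set of sites of Λ within sup-distance ℓ of x, and let Q⁺ be the union of the ω-clusters of its sites. Let 𝓔 be the event that some edge of ω touches Q.

Off 𝓔, apply the Lieb–Rivasseau inequality to Q. On 𝓔, if v ∈ Q⁺, use $C^\omega\le1=\bar C(v)$.

On 𝓔 with v ∉ Q⁺, set all angles in Q⁺ to 0, which increases the correlation. This produces fields $h_y\le4J$ on the neighbours of Q⁺. Integration by parts in a global rotation, followed by transverse monotonicity, gives
$$C^\omega(x,v)\le\langle\cos\phi_v\rangle_h=\sum_yh_y\langle\sin\phi_y\sin\phi_v\rangle_h\le2J\sum_{y\sim Q^+}C^\omega_{\Lambda\setminus Q^+}(y,v).$$
Given Q⁺ and 𝓔, the edges not touching Q⁺ are still independent with density ε′. So the term indexed by y has conditional mean at most $\bar C(y)$.

Altogether, $\bar C(x)\le\sum_yW(x,y)\bar C(y)$, where
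$$W(x,y)=\mathbf 1\{|x-y|=\ell\}\,C_J(x,y)+(1+2J)\,\mathbb P\big(\mathcal E,\ \mathrm{dist}(y,Q^+)\le1\big).$$
Put c = (ln 2)/ℓ. The first term contributes at most 1/2 to $\sum_yW(x,y)e^{c|x-y|}$. By counting open paths, the contribution of the second tends to 0 with ε′. So the sum is at most 3/4 for small ε′.

The maximum of $\bar C(x)e^{c|x-v|}$ is therefore attained where |x − v| ≤ ℓ. There it is at most 2. ∎

## 5. The XXZ model

Put N = 2S and $n_x=S_x^3+S\in\{0,\dots,N\}$. In this basis the off-diagonal part of −H is $\frac12\sum_{(x,y)}S_x^-S_y^+$, summed over arcs, and it has nonnegative entries. The Dyson expansion of $\mathrm{Tr}\,e^{-\beta H}$ thus defines a probability measure ℙ on periodic trajectories $(n(s))_{0\le s\le\beta}$.

We will modify trajectories only during a short time interval. This is why the result is uniform in β.

### 5.1 Bad sites are sparse

**Proposition 8.** There is δ = δ(z,Δ) > 0 with the following property. Let ε > 0, let K be large depending on z, Δ and ε, and suppose N ≥ K and β ≥ τ := K/N². Let 𝓑 be the set of sites x such that

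* $n_x(0)\notin[\delta N,(1-\delta)N]$, or
* some edge at x carries more than 2K hops during [0,τ].

Then 𝓑 is ε-sparse under ℙ.

*Proof.* **Step 1: loops.** We use the loop representation of Tóth, Aizenman–Nachtergaele and Ueltschi [To, AN, Ue]. Realize spin S as the symmetric subspace of N spins ½. For two spins ½, let 𝖳 be the swap, and let $\mathsf Q=|\psi\rangle\langle\psi|$ with ψ = ↑↓ + ↓↑. Then
$$s^1\otimes s^1+s^2\otimes s^2+\Delta\,s^3\otimes s^3=\tfrac{1+\Delta}4\,\mathsf T+\tfrac{1-\Delta}4\,\mathsf Q-\tfrac14 .$$
Expand the exponential, and write each symmetrizer as an average over permutations. The trace becomes an integral over the following objects.

* Each site x has N *strands*, which are copies of [0,β). A permutation $\pi_x$ glues the top of strand i to the bottom of strand $\pi_x(i)$.
* Each pair of strands at neighbouring sites carries Poisson *crosses* at rate (1+Δ)/4 and *bars* at rate (1−Δ)/4. Call these *links*. Write η for the set of links and ν for their intensity.
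* The strands carry spins ↑ or ↓, constant between links and across gluings. A cross exchanges the two spins. At a bar, the two spins just below are opposite, and so are the two just above.

The pair (π,η) determines $\mathcal L(\pi,\eta)$ closed loops, and there are $2^{\mathcal L}$ compatible spin assignments, each of weight one. Adding a link changes 𝓛 by at most 1. So does composing some $\pi_x$ with a transposition.

In the normalized measure, the numbers of up spins at the sites have law ℙ. Indeed, the spectral projections of $S_x^3$ are diagonal in the strand spins and commute with the symmetrizers. Every hop occurs at a link.

**Step 2: comparison with Poisson processes.** Given π, there is a coupling
$$\eta^-\subset\eta\subset\eta^+,$$
in which $\eta^-$ and $\eta^+\setminus\eta^-$ are independent Poisson processes of intensities ν/2 and 3ν/2.

This is Preston's birth-and-death coupling [Pr]. Links ω are born into η⁺ at rate 2ν, carry independent uniform marks in [0,1], and die at rate 1. A new link joins η⁻ if its mark is at most 1/4. It joins η if its mark is at most
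$$\tfrac12\,2^{\mathcal L(\eta\cup\omega)-\mathcal L(\eta)}\in[\tfrac14,1].$$
The process regenerates whenever η⁺ is empty, so it has a stationary law. By detailed balance, the stationary η has density proportional to $2^{\mathcal L}$ with respect to the Poisson law of intensity ν, as required.

Note that η⁺ has total rate 1 for each pair of neighbouring strands.

**Step 3: the permutations have long cycles.** Assume K ≥ 16 and put
$$h=\min(\beta,1/N),\qquad p=\lceil1/(Nh)\rceil,\qquad m=\lceil N/(4p)\rceil .$$
Since N²h ≥ K, we have
$$1/N\le ph\le2/N,\qquad p\le2N/K,\qquad m\ge K/8\ge2 .$$
Call x *short* if more than N/2 of its strands lie in cycles of $\pi_x$ of length less than p.

Condition on all $\pi_y$ with y ≠ x, and fix a strand i and a length l < p. Suppose the cycle of i has length l, and let j lie outside this cycle. The map $(\pi_x,j)\mapsto\pi'=(i\,j)\circ\pi_x$ is injective, because $j=(\pi')^l(i)$. It lowers the weight by a factor of at most 2. So the cycle of i has length l with conditional probability at most 2/(N−l) ≤ 4/N.

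The expected number of strands in cycles shorter than p is therefore at most 4p. By Markov's inequality, x is short with conditional probability at most 8p/N ≤ 16/K. By (D1), the short sites are (16/K)-sparse.

**Step 4: local patterns force both spin values.** Fix π. A *segment* at x is a set
$$\{i,\pi_x(i),\dots,\pi_x^{p-1}(i)\}\times[0,h)$$
made of p distinct strands, numbered 1,…,p in this order. If p ≥ 2 then h = β. So a segment is always a connected line of length ph, and it contains p points at time 0. The η⁺-intensity of links touching a segment is at most ph·zN ≤ 2z.

A cycle of length l ≥ p contains at least l/(2p) segments on disjoint strands. So at each site that is not short we can fix m such segments.

Fix a neighbour y of x, and suppose that neither site is short. A *pattern* consists of two of the fixed segments I, I′ at x and one fixed segment I″ at y, such that:

* exactly two links of η⁺ touch I ∪ I′ ∪ I″, and both belong to η⁻;
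* going along I″, the first link is a cross to I′ and the second is a bar to I;
* these links meet I′ and I on strands numbered at least p/2.

In a pattern, the spin on the initial part of I′ passes through the cross to I″ and travels up to the bar. It is therefore opposite to the spin on the initial part of I. So each pattern supplies at least p/2 up spins and p/2 down spins at x at time 0. Different patterns use different segments.

Let $Y_x$ be the number of patterns. By the Mecke formula,
$$\mathbb EY_x\ge m^2(m-1)\cdot\frac{p(1+\Delta)}{16}\cdot\frac{p(1-\Delta)}{16}\cdot\frac{(ph)^2}2\cdot e^{-6z}\ge c_1m,$$
where $c_1=2^{-14}(1-\Delta^2)e^{-6z}$.

Adding one link changes $Y_x$ by at most 2, and the links that can affect $Y_x$ have total intensity at most 4zm. The Poisson Poincaré inequality [LP] bounds the variance by the integrated mean square of this change. Hence $\mathrm{Var}\,Y_x\le16zm$, and
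$$\mathbb P(Y_x<c_1m/2\mid\pi)\le\frac{64z}{c_1^2m}\le\frac{512z}{c_1^2K}.$$
If $Y_x\ge c_1m/2$, there are at least $c_1mp/4\ge c_1N/16$ spins of each sign at x at time 0. Put $\delta=c_1/16$.

**Step 5: conclusion.** The number of η⁺-links on an edge during [0,τ] is Poisson with mean K. It exceeds 2K with probability at most 1/K.

Let $\mathcal B_1$ be the 1-neighbourhood of the short sites. Let $\mathcal B_2$ be the set of $x\notin\mathcal B_1$ such that $Y_x<c_1m/2$, or some edge at x has more than 2K such links. Then $\mathcal B\subset\mathcal B_1\cup\mathcal B_2$.

Given π, the set $\mathcal B_2$ is 3-dependent with one-point probabilities O(1/K). For large K, (D2) shows that $\mathcal B_1$ is (ε/2)-sparse, and that $\mathcal B_2$ is (ε/2)-sparse conditionally on π. Their union is ε-sparse. ∎

### 5.2 Proof of Theorem 1

**Constants.** We choose them in the following order.

1. Take ε from Lemma 4 with J′ = 2J.
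2. Take ε′ so that the 2-neighbourhood of any 2ε′-sparse set is ε-sparse.
3. Take K so that Proposition 8 holds with ε′, and Kδ²/16 ≥ 2J.
4. Take D ≥ 2K so that θ ≥ 1/2 and $\theta^{2zK}>1-\varepsilon'$. Put L = 3zD.
5. Take N ≥ K so large that L ≤ δN/2 and
$$\theta^{2zK}\Big(1+\frac{4L}{\delta N}\Big)^{-2zK}e^{-zKL/N}\ge1-\varepsilon'. \tag{6}$$

This defines $S_0$. Put $K_0=K/4$, so that the hypothesis on β reads β ≥ τ = K/N².

**The short-time kernel.** Fix configurations n and n′, and let b ∈ {0,1,−1}. After rescaling time to [0,1], the Dyson expansion gives
$$\langle n'|e^{-\tau H}|n+b\chi\rangle=\int\mathbf 1\{\partial t=n-n'+b\chi\}\,(\tau/2)^{\sum_ak_a}\prod_x\Phi_x\,dt. \tag{7}$$
Here $n_x(s)=n_x+b\chi_x+\xi_x(s)$ and
$$\Phi_x=\exp\Big(\frac{\tau\Delta}2\sum_{y\sim x}\int_0^1(n_x(s)-S)(n_y(s)-S)\,ds\Big)\prod_{\rm steps}\sqrt{j(N-j+1)} .$$
The product runs over the $k_x$ steps of $n_x(\cdot)$, and j is the larger value at each step. We set $\Phi_x=0$ if $n_x(\cdot)$ takes a value outside {0,…,N}.

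**A factorized lower bound.** Call x *admissible* if every y within distance 1 of x satisfies
$$\delta N\le n_y\le(1-\delta)N,\qquad|n'_y-n_y|\le zD.$$
This depends only on (n,n′). For admissible x put
$$r_x=\sqrt{(n_x-L)(N-n_x-L)}\ \ge\ \delta N/2,$$
$$c_x=\exp\Big(\frac{\tau\Delta}2\sum_{y\sim x}(n_x-S)(n_y-S)-\frac{z\tau NL}2\Big).$$
If x is admissible and every arc touching x or a neighbour of x is regular, define
$$\Phi_x^0=c_x\,(\theta r_x)^{k_x}\prod_{a\ni x}R(t_a).$$
Otherwise put $\Phi^0_x=0$. Note that $\Phi_x^0$ does not depend on b.

Suppose that $\Phi^0_x>0$ and that t satisfies the constraint in (7). By (2), every y within distance 1 of x has $|n_y(s)-n_y|\le L$ for all s. Two estimates follow.

* Each step factor lies between $r_x$ and $(1+4L/(\delta N))\,r_x$.
* The exponential in $\Phi_x$ lies between $c_x$ and $c_xe^{zKL/N}$.

By (3), this shows that
$$\Phi^0_x\le\Phi_x\quad\text{on the domain of integration in (7).} \tag{8}$$

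Now take b = 0, and suppose that no site within distance 1 of x lies in 𝓑. Then x is admissible, all relevant arcs have $k_a\le D$, and $k_x\le2zK$. The two estimates and (6) give
$$\Phi_x^0\ge(1-\varepsilon')\,\Phi_x. \tag{9}$$

**Expansion.** By (8), the kernel (7) equals $\sum_{A\subset\Lambda}I_A^b$, where
$$I_A^b=\int\mathbf 1\{\partial t=n-n'+b\chi\}\,(\tau/2)^{\sum_ak_a}\prod_{x\in A}\Phi^0_x\prod_{x\notin A}(\Phi_x-\Phi_x^0)_+\,dt\ \ge0 .$$
Let O = O(A) be the set of sites at distance at least 2 from Λ∖A. We may assume that all sites of A are admissible, since otherwise $I^b_A=0$.

Suppose u,v ∈ O. If x ∉ A, then neither x nor any neighbour of x lies in O. So the factor at x depends neither on b nor on the arcs inside O.

The factors with x ∈ A are products over arcs. In total, an arc a = (x,y) inside O has weight $\lambda_a^{k_a}R(t_a)^2$, where
$$2\lambda_a=\tau\theta^2r_xr_y\ge K\delta^2/16\ge2J.$$
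Lemma 5 therefore gives
$$I_A^{1}+I_A^{-1}\ge2\,C_{O,2J}(u,v)\,I_A^0. \tag{10}$$

**Summation.** Put $Z=\mathrm{Tr}\,e^{-\beta H}$ and $\Gamma(n,n')=\langle n|e^{-(\beta-\tau)H}|n'\rangle\ge0$. Let $M_{\pm1}(n)\ge0$ be the matrix element of $S_u^\pm S_v^\mp$ from n to n ± χ. Then
$$\langle S^1_uS^1_v+S^2_uS^2_v\rangle=\frac1{2Z}\sum_{n,n'}\Gamma(n,n')\sum_A\sum_{b=\pm1}M_b(n)\,I_A^b .$$
Keep only the nonzero terms with u,v ∈ O. In these terms u and v are admissible, so $M_b(n)\ge(\delta N)^2$. By (10),
$$\langle S^1_uS^1_v+S^2_uS^2_v\rangle\ge(\delta N)^2\sum_{n,n',A}\frac{\Gamma(n,n')\,I^0_A}{Z}\,C_{O(A),2J}(u,v). \tag{11}$$

The weights $\Gamma I^0_A/Z$ sum to one, and they describe the following experiment. Sample a trajectory from ℙ, with n = n(0) and n′ = n(τ). Then put each x in A independently, with probability $\Phi_x^0/\Phi_x$.

By (9), we can couple Λ∖A inside the union of the 1-neighbourhood of 𝓑 and an independent Bernoulli(ε′) set. By Proposition 8, Λ∖O then lies in the 2-neighbourhood of a 2ε′-sparse set, so it is ε-sparse. Lemma 4 bounds the right side of (11) below by
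$$(\delta N)^2\,C_{\Lambda,J}(u,v)=4\delta^2S^2\,C_{\Lambda,J}(u,v).\qquad∎$$
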